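\documentclass[a4paper,12pt]{article}
\usepackage{latexsym,amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\dm}{\mathrm{d}}
\newcommand{\ex}{\mathrm{e}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{lemm}[Thm]{Lemma}
\newtheorem{coro}[Thm]{Corollary}
\numberwithin{equation}{section}

\title{\textsf{Broken Translation Symmetry\\ for Electrons in a Lattice of Protons}}
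\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We consider the many-body Schr\"odinger operator for electrons in a three-dimensional periodic array of fixed protons, with unscreened Coulomb forces. We construct an array for which the neutral system has long range charge order with a larger unit cell than that of the protons, both in the ground state and at low positive temperature. In particular, the electron density of a crystal does not have to inherit the periodicity of its nuclei.
\end{abstract}

\section{Introduction}

In a celebrated paper Lieb and Lebowitz \cite{LL} prove that matter made of electrons and nuclei has a free energy proportional to its volume. For a crystal, where the nuclei are clamped in a periodic array, the corresponding theorem is due to Fefferman \cite{Fe} and, in greater generality, to Hainzl, Lewin, and Solovej \cite{HLS}. These results leave open what the electrons actually do. The first question to ask is whether, in the infinite volume limit, they have the periodicity of the nuclei.

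For convex approximations to the Schr\"odinger equation the answer is yes. This has been established for Thomas--Fermi theory \cite{LS}, for Thomas--Fermi--von Weizs\"acker theory \cite{CLL1}, and for the reduced Hartree--Fock model \cite{CLL2,CDL}. In the opposite direction, Ricaud \cite{Ri} shows that the minimizers of the Thomas--Fermi--Dirac--von Weizs\"acker functional lose the period of the nuclei once the coefficient of the exchange term is taken large enough. Charge order is also known for lattice models, notably the classical lattice Coulomb gas \cite{FILS} and the Falicov--Kimball model \cite{KL}, and for the one-dimensional quantum jellium \cite{BL,JJ}. We refer to \cite{BlLe} for a review. To our knowledge the question has remained open for the Schr\"odinger operator itself in three dimensions.

We show here that the period of the nuclei can be broken. All nuclei are protons, the electrons are fermions with spin $\frac12$, and there is no background charge. The only thing at our disposal is the position of the protons. We group them into widely separated molecules of two kinds, donors and acceptors. Every acceptor takes one electron from the donors, and there are twice as many donors as acceptors. Thus half of the donors are ionized, and we prove that they arrange themselves in one of two rock salt patterns.

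The usual methods are not readily available for this purpose. The hamiltonian has no evident reflection positivity, the Coulomb potential is not summable, and the spins of the ionized donors are almost free, so that one cannot count on a spectral gap. Instead we work with the Gibbs variational principle alone. Peierls contours are located by an unsharp measurement of the electron positions and are then erased. The measurement is sequential and is designed so that its cost in free energy is a small multiple of the size of the contours it finds.

Several ingredients are borrowed. The smearing of charges goes back to Onsager \cite{On}, and the translation of the interior of a contour to Dobrushin \cite{Do}. The electric field is repaired by a variant of the screening construction of Sandier, Serfaty, and Rougerie \cite{SS,RS}. We pass from energies to probabilities by exponential weights in the manner of Agmon \cite{Ag}; a different Peierls argument for gapless quantum spin systems is given by Yin and Lucas \cite{YL}. Distant nuclei have been used to simulate classical charges by Di Marino, Lewin, and Nenna \cite{DLN}, there with fractional nuclear charges.

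Section 2 contains the definitions and results. Sections 3 to 5 prove long range order for any pair of donor and acceptor, and Section 6 builds such a pair out of protons.

\section{The crystal and main results}

\textbf{2.1 Molecules}\bigskip\\
We use atomic units. A \textit{molecule} $X$ is a finite subset of $\R^3$ with one proton at each of its $Z_X$ points. Its hamiltonian is
\begin{align}
H_X=-\tfrac12\sum_j\Delta_j+\sum_{i<k}\frac{e_ie_k}{|y_i-y_k|}\,. \label{HX}
\end{align}
The first sum is over the electrons, whose positions are $x_j$. The second one is over all pairs of particles, electrons and protons, with positions $y_i$ and charges $e_i=\pm1$. $H_X$ acts on the fermionic Fock space over $L^2(\R^3;\mathbb{C}^2)$, with number operator $\cN$, and $E_X(n)$ is the bottom of its spectrum for $\cN=n$. For a chemical potential $\mu<0$ we set
\begin{align}
\Omega_X(\mu)&=\min_{n\ge0}\big(E_X(n)-\mu n\big)\,,\nonumber\\
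\cQ_X(\mu)&=\big\{Z_X-n\ \big|\ E_X(n)-\mu n=\Omega_X(\mu)\big\}\,.
\end{align}
The elements of $\cQ_X(\mu)$ are the \textit{allowed charges} of $X$. The kernel of $H_X-\mu\cN-\Omega_X(\mu)$ is its \textit{ground space}.

\begin{Prop}\label{DA}
There exist $\mu<0$ and molecules $\sD$, $\sA$ such that
\begin{align}
\cQ_{\sD}(\mu)=\{0,1\}\,,\qquad \cQ_{\sA}(\mu)=\{-1\}\,.\label{QDA}
\end{align}
\end{Prop}

The donor $\sD$ is a stretched hydrogen molecule. The acceptor $\sA$ is a large assembly of polar molecules, whose dipoles raise the electrostatic potential in its interior.\bigskip\\
\textbf{2.2 Long range order}\bigskip\\
Fix $\mu,\sD,\sA$ satisfying (\ref{QDA}) and a large lattice constant $R$. The protons of our crystal are at
\begin{align}
\sD+Rz\,,\ \ z\in\Z^3\,,\qquad\quad \sA+Rz\,,\ \ z\in\Z^2\times(2\Z+\tfrac12)\,.
\end{align}
This set is invariant under the lattice $R(\Z^2\times2\Z)$. We restrict it to the torus of side $RL$, $L$ even, and add as many electrons as there are protons. The hamiltonian $H$ is (\ref{HX}) with $|x|^{-1}$ replaced by the periodic Coulomb potential $G$, defined by $-\Delta G=4\pi(\delta_0-(RL)^{-3})$. At temperature $T>0$ we write $\la\cdot\ra$ for the expectation in the canonical Gibbs state. At $T=0$ it refers to an arbitrary ground state, pure or mixed.

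The order parameter is
\begin{align}
O=L^{-3}\sum_j\cos(k_*\cdot x_j)\,,\qquad k_*=\frac{\pi}{R}(1,1,1)\,.
\end{align}
It changes sign under the translation by $(R,0,0)$, which is a symmetry of $H$. For the two perfect rock salt patterns of ionized donors $O=\pm\frac12$.

\begin{Thm}\label{main}
For every $\eta>0$ there are $R_0,\theta_0>0$ and an even integer $\ell$ such that
\begin{align}
\big\la\,\big||O|-\tfrac12\big|\,\big\ra\le\eta
\end{align}
for all $R\ge R_0$, all $0\le T\le\theta_0/R$, and all $L\in\ell\mathbb{N}$ with $L\ge20\ell$.
\end{Thm}

Note that $R$ and $T$ are kept fixed as $L\to\infty$. Thus the electrons produce a Bragg peak at a wave vector which is not in the reciprocal lattice of the protons. The broken symmetry becomes visible in the one-electron density upon adding an infinitesimal potential.

\begin{coro}\label{field}
Let $R,T,L$ be as in Theorem \ref{main} with $\eta=1/16$, and let $\la\cdot\ra_u$ refer to the hamiltonian $H-u\sum_j\cos(k_*\cdot x_j)$. Then
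\begin{align}
\liminf_{L\to\infty}\,\la O\ra_u\ge\tfrac14\quad\mbox{for every }u>0\,.
\end{align}
\end{coro}

Since the free energy is even in $u$, every infinite volume limit of the free energy density has a kink at $u=0$.

The temperature scale $1/R$ is the natural one, being that of the Madelung energy. On the other hand our unit cell is very large, and we make no claim that the protons are in mechanical equilibrium. We treat only periodic boundary conditions. It would be of interest to include finite crystals with a free surface, and to prove that the order disappears at high temperature.

\section{Local form of the energy}

Fix a smooth radial $\chi\ge0$ with $\int\chi=1$ and support in $|x|\le1/50$, and write $\chi_y=\chi(\cdot-y)$. Let
\begin{align}
w=\chi*\chi*|x|^{-1}\,,\qquad v=|x|^{-1}-w\,.
\end{align}
Then $w$ is smooth and, by Newton's theorem, $0\le v\le|x|^{-1}$ and $v=0$ for $|x|\ge1/25$. For $a>0$ set $w_a(x)=a^{-1}w(x/a)$, correspondingly $v_a$, and
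\begin{align}
D_a(\nu,\nu')=\iint w_a(x-x')\,\nu(\dm x)\nu'(\dm x')\,,\qquad D_a(\nu)=D_a(\nu,\nu)\ge0\,.
\end{align}
With $\nu=\sum_ie_i\delta_{y_i}$ one has
\begin{align}
\sum_{i<k}\frac{e_ie_k}{|y_i-y_k|}=\sum_{i<k}e_ie_kv_a(y_i-y_k)+\tfrac12D_a(\nu)-\tfrac12\sum_iw_a(0)\,.\label{split}
\end{align}

We first look at a single molecule. Let $H_X^a$ be $H_X$ in the ball $|x|<a/8$ with Neumann boundary conditions. Cut off the functions in the ground space of $X$ smoothly to $\max_j|x_j|\le a^{1/2}$, and let $P$ project onto the resulting space. For the HVZ theorem and the IMS localization formula see \cite{CFKS}.

\begin{lemm}\label{one}
Fix $X$, $\mu<0$, and $n_0$. For large $a$,
\begin{align}
H^a_X-\mu\cN-\tfrac12D_a(\nu)\ge-\tfrac14\sum_j\Delta_j+c\,\cN-C\,.\label{crude}
\end{align}
On the subspace $\cN\le n_0$, and for every function $V$ of the positions with sufficiently small supremum norm,
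\begin{align}
H^a_X-\mu\cN-\Omega_X+V\ge PVP+c(1-P)-C\|VP\|^2-\mathcal{O}(a^{-\infty})\,.\label{fine}
\end{align}
Moreover $(H^a_X-\mu\cN-\Omega_X)P=\mathcal{O}(a^{-\infty})$.
\end{lemm}
\textbf{Proof}: For (\ref{crude}) use (\ref{split}) and drop the repulsion. By Neumann bracketing at a fixed large radius, the sum of the negative eigenvalues of $-\frac14\Delta-\sum_{y\in X}|x-y|^{-1}+|\mu|/2$ is bounded uniformly in $a$. The Pauli principle then gives (\ref{crude}).

If $n\ge1$ is a minimizer, then $E_X(n)\le E_X(n-1)+\mu$. By the HVZ theorem the ground space has a finite dimension $d$, consists of exponentially decaying functions, and is followed by a gap. In particular the last assertion holds. Now localize each electron by IMS inside or outside a radius of order $a^{1/2}$. An outer electron costs at least $|\mu|-o(1)$. Hence on $\cN\le n_0$ the operator $H_X^a-\mu\cN-\Omega_X$ has, below some fixed positive number, no more eigenvalues than the rank of $P$ on that subspace. Since $P$ supplies that many approximate eigenvectors, the operator is bounded below by $c(1-P)-\mathcal{O}(a^{-\infty})$. The Schwarz inequality for $(1-P)VP$ yields (\ref{fine}). $\Box$\medskip

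Until the end of Section 5 we measure lengths in units of $R$ and energies in units of $1/R$, and we set
\begin{align}
h=1/R\,,\qquad\theta=RT\,.
\end{align}
The torus now has side $L$, the kinetic energy is $-\frac h2\sum_j\Delta_j$, and the temperature is $\theta$. Constants $c,C$ depend only on $\mu,\sD,\sA,\chi$.

The points $z$ carrying a molecule are called \textit{sites}. The \textit{cell} of $x\in\Z^3$ is $I_x=x+[-\frac12,\frac12)^3$. A \textit{brick} is a set $I_x\cup I_{x+(0,0,1)}$ with $x_3$ even. It contains two donors and one acceptor. Let
\begin{align}
\rho_0=\tfrac12\sum_{\mathrm{donors}}\chi_z-\sum_{\mathrm{acceptors}}\chi_z\,,\qquad\rho=\sum_ie_i\chi_{y_i}-\rho_0\,,
\end{align}
and let $\bE$ be the periodic gradient field with $\mathrm{div}\,\bE=\rho$. Among all fields with this divergence it has the least $L^2$ norm. The potential $U=\chi*G*\rho_0$ is smooth and, up to a constant, independent of $L$. It is invariant under $\Z^2\times2\Z$ and under $x_3\mapsto1-x_3$. We may therefore normalize it to vanish at all donor sites. Since $G=v+\chi*\chi*G+\mathrm{const}$, and since the number of electrons is fixed,
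\begin{align}
H&=K+2\pi\int|\bE|^2+\mathrm{const}\,,\label{HK}\\
K&=\sum_j\big(-\tfrac h2\Delta_j-h^{-1}\mu-w(0)-U(x_j)\big)+\sum_{i<k}e_ie_kv(y_i-y_k)+\sum_z\kappa_z\,.\nonumber
\end{align}
The constants $\kappa_z$ will be chosen in a moment. For a union $W$ of bricks, $K_W$ denotes the same expression on the Fock space over $W$ with Neumann conditions. Likewise $K_z$ belongs to the ball of radius $1/8$ around the site $z$, and $n_z$ is the number of electrons in this ball.

We call the ball \textit{ideal} if its charge $q$ is allowed and all its electrons are within $h^{1/2}$ of $z$. By (\ref{split}), $K_z$ is the rescaled operator $h^{-1}(H_X^R-\mu\cN-\Omega_X)$ plus a function $V_z$, which is bounded for bounded $n_z$ and on ideal balls equals
\begin{align}
\tfrac12w(0)(q-q^2)-n_zU(z)+\mathrm{const}+\mathcal{O}(h^{1/2})\,.
\end{align}
For a donor the first two terms vanish, and an acceptor has only one allowed charge. We can thus choose $\kappa_z$ such that $V_z=\mathcal{O}(h^{1/2})$ on all ideal balls. Deviations are counted by
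\begin{align}
\cD_W=\#\{\mbox{electrons in $W$ outside the balls}\}+\sum_{z\in W,\ \mathrm{not\ ideal}}(1+n_z)\,.
\end{align}
$S$ denotes the von Neumann entropy.

\begin{lemm}\label{short}
Let $h$ be small and $\theta\le1$. For every state $\gamma$ on the Fock space over $W$,
\begin{align}
\Tr\gamma K_W-\theta S(\gamma)\ge ch^{-1}\la\cD_W\ra_\gamma-C(h^{1/2}+\theta)|W|\,.
\end{align}
For every choice of allowed charges in $W$ there is a pure state with these charges, with $\cD_W=0$, and with $\la K_W\ra\le Ch^{1/2}|W|$.
\end{lemm}
\textbf{Proof}: For the second claim take an antisymmetrized product of vectors in the range of $P$. For the first one impose Neumann conditions on all spheres and brick faces, and drop the repulsion of the electrons outside the balls. This gives
\begin{align}
K_W+Ch^{1/2}|W|\ge K'=\sum_{z\in W}K_z'+\sum_{j\ \mathrm{outside}}\big(-\tfrac h2\Delta_j+ch^{-1}\big)\,,
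\end{align}
where $K_z'=K_z+Ch^{1/2}$. By (\ref{crude}) for large $n_z$, and by (\ref{fine}) otherwise, $K'_z\ge ch^{-1}(1+n_z)(1-P)$. The range of $P$ is supported on ideal configurations. Hence $K'\ge ch^{-1}\cD_W$.

A convex combination of this bound and (\ref{crude}) shows that $K'_z\ge c\sum_j(-h\Delta_j+h^{-1})$ as forms on the range of $1-P$. By the min-max principle
\begin{align}
\Tr\ex^{-K'_z/2}\le d+\exp\big(Ch^{-3/2}\ex^{-c/h}\big)\le C\,,
\end{align}
and the same holds for the outer part of each brick. Therefore $S(\gamma)\le\frac12\Tr\gamma K'+C|W|$ by the Gibbs variational principle, and the claim follows. $\Box$\medskip

We turn to the field energy. Let $u_x$ solve $-\Delta u_x=\frac12\chi_x$ in $I_x$ with Dirichlet conditions, extended by zero. Set $\bF_x=-\nabla u_x$ and $\kappa=\|\bF_x\|_2^2=\frac12\int u_x\chi_x$. With $(-1)^x=(-1)^{x_1+x_2+x_3}$, the two rock salt fields are
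\begin{align}
\bE^\sigma=\sigma\sum_x(-1)^x\bF_x\,,\qquad\sigma=\pm1\,.
\end{align}
By odd reflection $\bE^\sigma$ is the gradient of a smooth bounded function and has divergence $\frac\sigma2\sum_x(-1)^x\chi_x$. Its flux through every $2\times2$ square of cell faces vanishes. We define
\begin{align}
\epsilon_x=\min_{s=\pm1}\int_{I_x}|\bE-s\bF_x|^2=\int_{I_x}|\bE|^2+\kappa-2\Big|\int u_x\rho\,\Big|\,.\label{eps}
\end{align}
If the balls meeting $I_x$ are ideal, and no other electron is within $1/50$ of $I_x$, then $|\int u_x\rho|=\kappa+\mathcal{O}(h^{1/2})$. Consequently, if no electron is within $1/4$ of $\partial W$,
\begin{align}
\int_W|\bE|^2\ge\kappa|W|+\sum_{x\in W}\epsilon_x-C\cD_W-Ch^{1/2}|W|\,.\label{long}
\end{align}

Next we coarse grain. Let $\delta$ be small, $m$ a large even integer, and
\begin{align}
\ell=m^2\,,\qquad\Lambda=\delta\ell^2\,.
\end{align}
The parameters are chosen in the order $\delta$, then $m$, then $h$ and $\theta$. Constants $C_\ell$ may depend on $\delta$ and $m$. No constant depends on $L$.

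Divide the torus into cubic \textit{blocks} $B$ of side $\ell$, each a union of bricks. $N_B$ is the number of electrons in $B$, and $2B$, $3B$ are the concentric open cubes of side $2\ell$, $3\ell$. Let $\mathcal{A}_B$ be the set of electron configurations in which every electron in $3B$ sits exactly on a site and every site in $3B$ has an allowed charge. With the Euclidean distance on configurations $\underline{x}=(x_j)$ we put
\begin{align}
Y_B=\max\Big\{\Big(\Lambda^{-1}\sum_{x\in3B}\epsilon_x\Big)^{1/2},\ \ell^3\,\mathrm{dist}(\underline{x},\mathcal{A}_B)\Big\}\,.
\end{align}
Suppose $Y_B\le2$. Away from $\partial(3B)$, every electron in $3B$ is then within $2\ell^{-3}$ of a site. The donor $x$ has charge $(1+s_x)/2$ with $s_x=\pm1$, and
\begin{align}
\rho=\tfrac12\sum_xs_x\chi_x+\mathcal{O}(\ell^{-3})\,.\label{rho}
\end{align}
In particular the minimum in (\ref{eps}) is attained at $s_x$. We call $\sigma_x=(-1)^xs_x$ the \textit{phase} at $x$.

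\begin{lemm}\label{good}
Let $Y_B\le2$ and set $d_x=\ell^{-6}+\sum_{|y-x|_\infty\le5}\epsilon_y$.\medskip\\
(i) For $x\in2B$ and $|y-x|_\infty\le3$ one has $|\bE(y)-\bE^{\sigma_x}(y)|\le Cd_x^{1/2}$.\medskip\\
(ii) There is a sign $\sigma_B$ such that $\sigma_x=\sigma_B$ for all but $C_1\Lambda^{3/2}$ donors in $2B$.
\end{lemm}
\textbf{Proof}: Let $x,y$ be neighbors with $\sigma_x\ne\sigma_y$, so that $s_x=s_y$. Take a fixed smooth $f\ge0$ supported in the interior of $I_x\cup I_y$ and positive at the center of the common face. On that face the outward normal components of $\bF_x$ and $\bF_y$ are positive. Integration by parts and (\ref{rho}) give $|\int(\bE-s_x\bF_x-s_y\bF_y)\cdot\nabla f|\ge c$. Thus
\begin{align}
\epsilon_x+\epsilon_y\ge c\,.\label{bond}
\end{align}
So $2B$ contains at most $C\Lambda$ such pairs, and (ii) is the isoperimetric inequality for a discrete cube.

On the cells $I_y$ with $|y-x|_\infty\le5$, the gradient field $\bE-\bE^{\sigma_x}$ has $L^2$ norm at most $Cd_x^{1/2}$, and its divergence is bounded by $Cd_x^{1/2}$. If the phase is constant there, this follows from (\ref{eps}) and (\ref{rho}). Otherwise it holds because $d_x\ge c$ by (\ref{bond}). The interior gradient estimate for Poisson's equation proves (i). $\Box$\medskip

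We take $C_1\delta^{3/2}<1/10$. If two blocks touch, their doubles share at least $\ell^3$ donors. Hence touching blocks with $Y_B\le2$ have the same sign.

\section{Erasing contours}

For a state $\gamma$ of the crystal with finite energy let $\cF(\gamma)=\Tr\gamma H-\theta S(\gamma)$. We fix the constant in (\ref{HK}) such that $\min\cF=0$. The following estimate holds for all states, not only in equilibrium.

\begin{Prop}\label{key}
Let $\delta$ be sufficiently small, then $m$ sufficiently large, then $h$ and $\theta$ sufficiently small. For every state $\gamma$ and every set $\cS$ of blocks,
\begin{align}
\sum_{B\in\cS}\big\la(1+N_B)1_{\{Y_B>2\}}\big\ra_\gamma\le C_\ell\big(\cF(\gamma)+(h+\theta)|\cS|\big)\,.
\end{align}
\end{Prop}
\textbf{Proof}: We may assume $\cS\ne\emptyset$. In Steps 1 to 3 the electron positions are given, and we describe a random procedure which produces a finite record. In Step 4 this procedure is turned into a quantum measurement. The last two steps use the record to lower the free energy.\medskip\\
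\textbf{Step 1} (Exploration). Let $\vartheta$ be a Lipschitz function which is $0$ on $[0,1]$ and $\pi/2$ on $[\frac32,\infty)$. To \textit{test} a block $B$ means to declare it \textit{bad} with probability $\sin^2\vartheta(Y_B)$, and otherwise to declare it \textit{good} and note its sign $\sigma_B$. Let $|B-B'|$ be the maximum distance on the torus of blocks and
\begin{align}
\beta(B,B')=c_0(1+|B-B'|)^{-6}\,,
\end{align}
with an absolute constant $c_0$ such that $\sum_{B'}\beta(B,B')\le\frac12$.

Initially the blocks of $\cS$ are called. As long as some called block is untested, we test the first such block $B$, in a fixed order, and make further calls according to three rules.
\begin{itemize}
\item[(a)] Each block $B'$ is called, independently, with probability $\beta(B,B')$.
\item[(b)] If $B$ is bad, all $B'$ with $|B-B'|\le6$ are called.
\item[(c)] Once there are $L/\ell$ bad blocks, all blocks on three fixed coordinate circles, one in each direction, are called.
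\end{itemize}
Rule (a) will pay for the influence of distant electrons on $\bE$, and rule (c) deals with the topology of the torus.

Let $\cT$ be the final set of tested blocks and $\Gamma$ that of bad blocks. Counting calls, $\Ex|\cT|\le|\cS|+\frac12\Ex|\cT|+C\,\Ex|\Gamma|$. Thus
\begin{align}
\Ex|\cT|\le2|\cS|+C\,\Ex|\Gamma|\,.\label{tested}
\end{align}
For fixed $B'$, the expected number of calls it receives under (a) is $\Ex\sum_{B\in\cT}\beta(B,B')$. After the first such call, the expected number of further ones is at most $\frac12$. Therefore
\begin{align}
\Ex\sum_{B\in\cT}\beta(B,B')\le\tfrac32\,\mathbb{P}(B'\in\cT)\,.\label{calls}
\end{align}
\textbf{Step 2} (The shift). Give the sign $+1$ to bad blocks. For nearest neighbor blocks let $\omega_{BB'}=\sigma_B\sigma_{B'}$ if one of them is bad, and $\omega_{BB'}=1$ otherwise. Since touching good blocks have the same sign, $\omega_{BB'}=\sigma_B\sigma_{B'}$ whenever both are tested. Hence the product of $\omega$ along a closed path is $1$ if the path avoids $\Gamma$ or lies in $\cT$. By (b) this applies to every elementary square. It also applies to some circle in each coordinate direction: by (c) if $|\Gamma|\ge L/\ell$, and otherwise because some circle avoids $\Gamma$. These paths generate all cycles. So there are signs $\tau_B$, normalized at a fixed block, with
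\begin{align}
\omega_{BB'}=\tau_B\tau_{B'}\,.
\end{align}
Let $\Gamma_k$ be the union of the blocks within distance $k$ of $\Gamma$, and view $\sigma$ and $\tau$ as functions on the torus. Then $\tau$ is locally constant outside $\Gamma_1$, and $\sigma\tau$ is locally constant on $\Gamma_5$.

Choose $t$ uniformly in $\{0,2,\dots,\ell-2\}^3$ and let $W=\Gamma_3+t$, so that $\Gamma_2\subset W\subset\Gamma_4$. Subdivide all translated blocks $B+t$ into \textit{cubes} $b$ of side $m$. Let $\iota_b\in\{0,1\}$ be the value of $(1-\tau)/2$ at the center of $b$. If $b=[y_1,y_1+m)\times b_\perp$, and $b'$ is the next cube in the first coordinate direction, we define
\begin{align}
\hat b=[y_1-\iota_b,\ y_1+m-\iota_{b'})\times b_\perp\,,\qquad\hat W=\bigcup_{b\subset W}\hat b\,.
\end{align}
The boxes $\hat b$ tile the torus and are unions of bricks, and $\Gamma_1\subset\hat W$. Outside $W$, and also within $\ell/2$ of $\partial W$, one has $b=\hat b+(\iota_b,0,0)$. These translations define a bijection $J$ from the complement of $\hat W$ onto that of $W$, which is locally a symmetry of the crystal. In particular $|\hat W|=|W|$.

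A neighborhood of $\partial\hat W$ consists of good blocks. Hence no electron is within $1/4$ of $\partial\hat W$. Note that $J$ turns the phase $\sigma$ into $\sigma\tau$.\medskip\\
\textbf{Step 3} (Integer charges). For $b\subset W$ let $\Phi_b$ be the outward flux of $\bE$ through $\partial\hat b\cap\partial\hat W$. We look for integers $q_b$ which absorb these fluxes.

Give each electron in $\hat W$ a label $b_j$, equal to $b$ with probability $\pi_b(x_j)=\int_{\hat b}\chi_{x_j}$. For touching cubes $b\ne b'$ in $W$ set
\begin{align}
\Phi_{bb'}=\big(\mbox{flux of $\bE$ from $\hat b$ to $\hat b'$}\big)-\sum_{j:\,b_j=b}\pi_{b'}(x_j)+\sum_{j:\,b_j=b'}\pi_b(x_j)\,.
\end{align}
Since $\rho_0$ is neutral on each brick, Gauss' law shows that $\Phi_b+\sum_{b'}\Phi_{bb'}$ is the number of protons in $\hat b$ minus the number of labels $b$. For each pair choose an integer $k_{bb'}=-k_{b'b}$ within distance $1$ of $\Phi_{bb'}$, the value $k$ having probability $\cos^2(\frac\pi2(\Phi_{bb'}-k))$. Then
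\begin{align}
q_b=\Phi_b+\sum_{b'}a_{bb'}\,,\qquad a_{bb'}=\Phi_{bb'}-k_{bb'}=-a_{b'b}\,,\quad|a_{bb'}|\le1\,,\label{qb}
\end{align}
is an integer, determined by the labels and the $k_{bb'}$. The sum of the $q_b$ is the total charge in $\hat W$.

Among the cells of $\hat b$ which touch $\partial\hat W$, let $d_b$ be the sum of the $d_x$, and let $M_b$ be the number of those whose phase differs from the sign of their block. Apply Lemma \ref{good}(i) on each $2\times2$ square of the boundary, through which $\bE^\pm$ has no flux. Since $d_b\le C\Lambda$, we get for small $\delta$
\begin{align}
|q_b|\le26+Cm\,d_b^{1/2}\le\tfrac12m^3\,.\label{qbound}
\end{align}

Finally set $\mathcal{C}_b=m^{5/3}(1+d_b)+M_b$ if $b$ touches $\partial W$, and $\mathcal{C}_b=1$ otherwise. There are at most $Cm^2|\Gamma|$ cubes of the first kind and $Cm^3|\Gamma|$ of the second. In the average over $t$, a given cell touches $\partial\hat W$ with probability at most $C/\ell$. Together with Lemma \ref{good}(ii) this yields
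\begin{align}
\Ex\sum_{b\subset W}\mathcal{C}_b\le C\big(m^{11/3}+\delta^{3/2}m^4\big)\Ex|\Gamma|\,.\label{cost}
\end{align}
\textbf{Step 4} (Cost of the measurement). The \textit{record} $\alpha$ consists of the results of all tests and calls, the vector $t$, and the integers $q_b$. Its probability $p_\alpha(\underline{x})$ is symmetric in the electron positions. Let
\begin{align}
\bar p_\alpha=\la p_\alpha\ra_\gamma\,,\qquad\gamma_\alpha=\bar p_\alpha^{\,-1}\sqrt{p_\alpha}\,\gamma\sqrt{p_\alpha}\,.
\end{align}
From now on $\Ex$ includes the average over the positions in the state $\gamma$. The map $\psi\mapsto(\sqrt{p_\alpha}\psi)_\alpha$ is an isometry, and discarding off-diagonal blocks increases entropy. With the IMS formula we obtain
\begin{align}
\sum_\alpha\bar p_\alpha\cF(\gamma_\alpha)\le\cF(\gamma)+\frac h2\Big\la\sum_\alpha|\nabla\sqrt{p_\alpha}|^2\Big\ra_\gamma-\theta\sum_\alpha\bar p_\alpha\log\bar p_\alpha\,.\label{IMS}
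\end{align}
Each test, including its random calls, adds a bounded amount to the entropy of the record. The choice of $t$ adds $C_\ell$, and by (\ref{qbound}) the $q_b$ add at most $C_\ell\,\Ex|\Gamma|$. So the last term is at most $C_\ell\theta\,\Ex|\cT|$.

To a single random choice with probabilities $f_k^2$ attach the number $\sum_k|\nabla f_k|^2$. Because $\sum_kf_k\nabla f_k=0$, the number attached to a sequence of choices is the expected sum of the individual ones. Passing from the full history to the record can only decrease it, by the Schwarz inequality.

It remains to estimate the individual choices. The calls and $t$ contribute zero. A label contributes at most $C$, since $\pi_b$ is nonnegative with bounded second derivatives. By scaling $|\nabla^2G(x)|\le C|x|^{-3}$ uniformly in $L$, and so
\begin{align}
|\nabla_{x_j}\bE(y)|\le C(1+|x_j-y|)^{-3}\,.
\end{align}
Furthermore $(\sum_{x\in3B}\epsilon_x)^{1/2}$ is the distance in $L^2(3B)$ from $\bE$ to a fixed set, and $\sigma_B$ is locally constant on $\{Y_B<2\}$. Thus the test of $B$, and also the choice of all $k_{bb'}$ with $b$ meeting $B$, contribute at most $C_\ell\sum_{B'}\beta(B,B')(1+N_{B'})$. Only tested blocks $B$ occur here. By (\ref{calls}), the gradient term in (\ref{IMS}) is at most $C_\ell h\,\Ex\sum_{B'\in\cT}(1+N_{B'})$.

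A good block has $N_B\le C\ell^3$, and a bad one has $N_B\le C\ell^3+\cD_B$. Using (\ref{tested}) we arrive at
\begin{align}
\sum_\alpha\bar p_\alpha\cF(\gamma_\alpha)\le\cF(\gamma)+C_\ell(h+\theta)\Big(|\cS|+\Ex\big(|\Gamma|+\cD_{\hat W}\big)\Big)\,.\label{upper}
\end{align}
\textbf{Step 5} (Trial state and screening). Fix $\alpha$. In the state $\gamma_\alpha$ no electron is near $\partial\hat W$, and the number of electrons in $\hat W$ is fixed by $\sum_bq_b$. Let $\gamma^{\mathrm{in}}$ and $\gamma^{\mathrm{out}}$ be the reduced states on $\hat W$ and on its complement. The expectation of $K$ is the sum of the two corresponding parts, and $S(\gamma_\alpha)\le S(\gamma^{\mathrm{in}})+S(\gamma^{\mathrm{out}})$.

We define a new state $\gamma'$. Outside $W$ it is $\gamma^{\mathrm{out}}$ transported by $J$. In $W$ it is the pure state of Lemma \ref{short} for the rock salt pattern of phase $\sigma\tau$, except that in each cube $b$ the charge of $|q_b|$ donors is changed so as to give $b$ the total charge $q_b$. This is possible by (\ref{qbound}). The state $\gamma'$ has the correct number of electrons, and $S(\gamma')=S(\gamma^{\mathrm{out}})$.

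Take any old configuration with $p_\alpha>0$, so that (\ref{qb}) holds for some $a_{bb'}$, and any configuration of the new electrons in $W$. Let $\rho'$ and $\bE'$ be the new charge and field. We claim that
\begin{align}
\int|\bE'|^2\le\int_{\hat W^c}|\bE|^2+\kappa|W|+C\sum_{b\subset W}\mathcal{C}_b\,.\label{screen}
\end{align}

Let $\bar{\bE}=\bE\circ J^{-1}$ outside $W$ and $\bar{\bE}=\bE^{\sigma\tau}$ in $W$. Its squared norm is the sum of the first two terms in (\ref{screen}). Let $g$ be the jump of its outward normal component across $\partial W$, and let $y_{bb'}=y_{b'b}$ be a common boundary point of touching cubes. By antisymmetry of $a_{bb'}$ we have $\rho'-\mathrm{div}\,\bar{\bE}=\sum_b\nu_b$ with
\begin{align}
\nu_b=\mathrm{sgn}(q_b)\sum_{x\in b\ \mathrm{changed}}\chi_x+r_b-g\,\dm S\big|_{\partial b\cap\partial W}-\sum_{b'}a_{bb'}\chi_{y_{bb'}}\,.
\end{align}
Here $r_b$ accounts for the extension of the new molecules. It is supported in $b$, has integral zero, and is bounded by $Ch^{1/2}$. By (\ref{qb}) each $\nu_b$ is neutral. It is supported in the concentric cube $b^+$ of side $m+2$. Solving the Neumann problem in $b^+$, we obtain a field $\bV_b$ which vanishes outside $b^+$ and satisfies $\mathrm{div}\,\bV_b=\nu_b$. Its $L^2$ norm is the supremum of $\int f\dm\nu_b$ over functions on $b^+$ with mean zero and $\|\nabla f\|_2\le1$.

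Such functions obey $\|f\|_6\le C$ and $\int_{\partial b}f^2\le Cm$. Hence the volume terms of $\nu_b$ contribute at most $C(1+|q_b|^{5/6})$. On each $2\times2$ square of the boundary insert the field $\bE^{\sigma_x}$ of one adjacent cell of $\hat b$. This splits $g=g_1+g_2$, where $\int g_1^2\le Cd_b$ by Lemma \ref{good}(i). The function $g_2$ is bounded, lives on at most $M_b$ squares, and has mean zero on each of them. Thus $g_1$ contributes at most $C(md_b)^{1/2}$. By the trace and Poincar\'e inequalities on the unit scale, $g_2$ contributes at most $CM_b^{1/2}$. In view of (\ref{qbound}),
\begin{align}
\|\bV_b\|_2^2\le C\mathcal{C}_b\,,\qquad\int|\dm\nu_b|\le C\mathcal{C}_b\,.
\end{align}

For the cross term note that $\sigma\tau$ is constant on $b^+$ and write
\begin{align}
\int\bar{\bE}\cdot\bV_b=\int\bE^{\sigma\tau}\cdot\bV_b+\int_{b^+\setminus W}\big(\bar{\bE}-\bE^{\sigma\tau}\big)\cdot\bV_b\,.
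\end{align}
The first integral is at most $C\int|\dm\nu_b|$, because $\bE^{\sigma\tau}$ has a bounded potential. The second is at most $C(d_b+M_b)^{1/2}\|\bV_b\|_2$ by Lemma \ref{good}(i). The cubes $b^+$ have bounded overlap, and $\|\bE'\|_2\le\|\bar{\bE}+\sum_b\bV_b\|_2$. This proves (\ref{screen}).\medskip\\
\textbf{Step 6} (Conclusion). Since $\cF(\gamma')\ge0$, Lemma \ref{short}, (\ref{long}), and (\ref{screen}) imply
\begin{align}
\cF(\gamma_\alpha)\ge\Big\la2\pi\sum_{x\in\hat W}\epsilon_x+ch^{-1}\cD_{\hat W}-C\sum_{b\subset W}\mathcal{C}_b\Big\ra_{\gamma_\alpha}-C_\ell(h^{1/2}+\theta)|\Gamma|\,.
\end{align}
A bad block has $Y_B\ge1$. For small $h$ this forces $\sum_{x\in3B}\epsilon_x\ge\Lambda$ or $\cD_{3B}\ge1$. As $3B\subset\hat W$, it follows that
\begin{align}
\sum_{x\in\hat W}\epsilon_x+\Lambda\cD_{\hat W}\ge\tfrac1{27}\delta m^4|\Gamma|\,.
\end{align}
This gain dominates the cost (\ref{cost}) if first $\delta$ is small and then $m$ is large. For small $h$ and $\theta$ we conclude that
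\begin{align}
\sum_\alpha\bar p_\alpha\cF(\gamma_\alpha)\ge\Ex\big(|\Gamma|+\cD_{\hat W}\big)\,.
\end{align}
Combined with (\ref{upper}) this gives $\Ex(|\Gamma|+\cD_{\hat W})\le2\cF(\gamma)+C_\ell(h+\theta)|\cS|$. A block in $\cS$ with $Y_B>2$ is certain to be declared bad, and $N_B\le C\ell^3+\cD_B$. Proposition \ref{key} follows. $\Box$

\section{The Peierls argument}

We apply Proposition \ref{key} to reweighted versions of the equilibrium state $\gamma_0$.

\begin{lemm}\label{tilt}
Let $0\le F\le1$ be a symmetric Lipschitz function of the positions with $\la F^2\ra>0$, and let $\gamma_F=F\gamma_0F/\la F^2\ra$. Then
\begin{align}
\cF(\gamma_F)\le\frac h2\,\frac{\la|\nabla F|^2\ra}{\la F^2\ra}-\theta\log\la F^2\ra\,.
\end{align}
\end{lemm}
\textbf{Proof}: Let $\tilde\gamma=\gamma_0^{1/2}F^2\gamma_0^{1/2}$. Since $\gamma_0$ commutes with $H$, the IMS identity for eigenfunctions gives
\begin{align}
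\Tr F\gamma_0FH=\Tr\tilde\gamma H+\tfrac h2\la|\nabla F|^2\ra\,.
\end{align}
For $\theta=0$ the first term on the right vanishes. For $\theta>0$ our normalization means $H=-\theta\log\gamma_0$. Since $\tilde\gamma\le\gamma_0$, operator monotonicity of the logarithm yields $\Tr\tilde\gamma H\le-\theta\,\Tr\tilde\gamma\log\tilde\gamma$. Finally $\tilde\gamma$ has the same nonzero eigenvalues as $F\gamma_0F$. $\Box$\bigskip\\
\textbf{Proof of Theorem \ref{main}}: Let $\mathcal{G}_B\subset\mathcal{A}_B$ consist of the configurations in which all but $C_1\Lambda^{3/2}$ donors of $2B$ have the same phase, and set
\begin{align}
\xi_B=\min\big\{1,\ \big(\ell^3\,\mathrm{dist}(\underline{x},\mathcal{G}_B)-2\big)_+\big\}\,.
\end{align}
By Lemma \ref{good}(ii), $\xi_B\le1_{\{Y_B>2\}}$. We call $B$ \textit{ordered} if $\xi_B<1$. An ordered block has a majority phase $\sigma_B$, and this is the same for touching ordered blocks.

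In contrast to $Y_B$, the function $\xi_B$ is local: $\nabla_{x_j}\xi_B=0$ if $x_j$ is outside the closure of $3B$. Hence $\Xi=\sum_{B\in\cS}\xi_B$ satisfies $|\nabla\Xi|^2\le C_\ell|\cS|$. For $\lambda>0$ and $F=\ex^{\lambda(\Xi-|\cS|)/2}$, Lemma \ref{tilt} gives
\begin{align}
\cF(\gamma_F)\le(C_\ell h\lambda^2+\theta\lambda)|\cS|\,.
\end{align}
By Proposition \ref{key}, $\la\Xi\ra_{\gamma_F}\le|\cS|/2$ once $h$ and $\theta$ are small depending on $\ell$ and $\lambda$. By convexity in $\lambda$, $\log\la\ex^{\lambda\Xi}\ra\le\lambda\la\Xi\ra_{\gamma_F}$. Therefore, in equilibrium and for every set $\cS$,
\begin{align}
\mathbb{P}\big(\mbox{no block of $\cS$ is ordered}\big)\le\ex^{-\lambda|\cS|/2}\,.\label{Peierls}
\end{align}

Cut the torus open into a cube of blocks. In such a cube, the outer boundary of a connected set, as seen from any block outside it, is connected if diagonal steps are admitted \cite{Ti}. Suppose two given blocks are not joined by a path of ordered blocks. Then some diagonally connected set of non-ordered blocks contains one of them or separates them. If this set has $n$ elements, it lies within distance $Cn$ of one of the two blocks, so there are at most $C^n$ possibilities. By (\ref{Peierls}) the event has probability at most $C\ex^{-\lambda/2}$ for large $\lambda$.

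Set $\sigma_B=0$ for non-ordered blocks, and let $\bar\sigma$ be the average of all $\sigma_B$. We have shown that
\begin{align}
\la1-|\bar\sigma|\ra\le\la1-\bar\sigma^2\ra\le C\ex^{-\lambda/2}\,.
\end{align}
The cosine in $O$ equals $(-1)^x$ at the donor $x$ and vanishes at the acceptors. So an ordered block contributes $\ell^3(-\frac12\sigma_B+\mathcal{O}(\delta^{3/2}+\ell^{-3}))$ to $L^3O$. Any other block contributes at most $N_B$ in absolute value, and these terms are bounded by Proposition \ref{key} with $\gamma=\gamma_0$. Altogether
\begin{align}
\big\la\,\big||O|-\tfrac12\big|\,\big\ra\le C\big(\delta^{3/2}+\ell^{-3}+\ex^{-\lambda/2}\big)+C_\ell(h+\theta)\,.
\end{align}
Choosing in turn $\delta$, $m$, $\lambda$, and then $h$ and $\theta$, we make this smaller than $\eta$. $\Box$\bigskip\\
\textbf{Proof of Corollary \ref{field}}: Take $\gamma_0$ translation invariant. By Theorem \ref{main} and symmetry, $O\ge\frac38$ has probability at least $\frac14$. Let $F=f(O)$ with $0\le f\le1$ Lipschitz, $f=0$ below $\frac14$, and $f=1$ above $\frac38$. By Lemma \ref{tilt}, $\cF(\gamma_F)$ is bounded uniformly in $L$. Let $\gamma_u$ be an equilibrium state for the perturbed hamiltonian, with $u$ expressed in our present units. By the variational principle
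\begin{align}
-uL^3\la O\ra_u\le\cF(\gamma_u)-uL^3\la O\ra_u\le\cF(\gamma_F)-\tfrac14uL^3\,.
\end{align}
Now let $L\to\infty$. $\Box$

\section{Donors and acceptors}

We return to atomic units and prove Proposition \ref{DA}. We need the standard theory of molecules at large separation, due for atomic fragments to Morgan and Simon \cite{MS}.

\begin{lemm}\label{far}
Let $X(r)=\bigcup_i(X_i+ry_i)$ with finitely many fixed molecules $X_i$ and distinct points $y_i$, and let $\mu<0$. As $r\to\infty$, the spectrum of $H_{X(r)}-\mu\cN-\sum_i\Omega_{X_i}(\mu)$ below some fixed $c>0$ consists of eigenvalues tending to zero. Their number is the product of the dimensions of the ground spaces of the $X_i$. To every order in $1/r$, these eigenvalues and their spectral subspace are given by Rayleigh--Schr\"odinger perturbation theory in the multipole expansion of the interaction between the fragments, followed by antisymmetrization. The expansion may be used to compute expectations of polynomials in the positions.
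\end{lemm}
\textbf{Proof}: As in Lemma \ref{one}, the Pauli principle and IMS localization bound the number of low eigenvalues from above. The reduced resolvent of the uncoupled fragments preserves exponential decay. Hence the truncated perturbation series spans an almost invariant subspace of the right dimension, with an error of arbitrarily high order in $1/r$. Overlaps between different assignments of the electrons are exponentially small. The gap then identifies this subspace with the spectral subspace up to the same order. The low eigenvalues lie at least $|\mu|-o(1)$ below the ionization threshold. By Agmon's estimate \cite{Ag} their eigenfunctions decay exponentially in the distance from the protons, uniformly in $r$. This gives the last claim. $\Box$\bigskip\\
\textbf{Proof of Proposition \ref{DA}}:\medskip\\
\textbf{Step 1} (The donor). For a single proton $E(0)=0$, $E(1)=-\frac12$, $E(2)>-1$, and $E(n)\ge-1-(n-2)/8$ for $n\ge2$. Its allowed charges are therefore $\{0,1\}$ at $\mu=-\frac12$, and $\{0\}$ on some interval $(-\frac12,\mu_1)$.

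For two protons at distance $r$, Lemma \ref{far} at $\mu=-\frac12$ gives the familiar expansions
\begin{align}
E(0)=r^{-1},\quad E(1)=-\tfrac12-\tfrac94r^{-4}+\mathcal{O}(r^{-5})\,,\quad E(2)=-1+\mathcal{O}(r^{-6})\,.
\end{align}
Together with the Pauli principle it also gives $E(n)+n/2\ge cn$ for $n\ge3$. Fix a large $r$, call this molecule $\sD$, and set $\mu=E(2)-E(1)$. Then $\mu\in(-\frac12,\mu_1)$ and $\cQ_{\sD}(\mu)=\{0,1\}$.

Fix $g>0$ with $\mu-g>-\frac12$. We call a molecule \textit{inert} if $0$ is its only allowed charge both at $\mu-g$ and at $\mu$. The hydrogen atom is inert. By Lemma \ref{far}, so is a union of sufficiently distant inert molecules.\medskip\\
\textbf{Step 2} (A nonzero multipole). Consider two hydrogen atoms at $\mp(0,0,r/2)$, with a new and much larger $r$. The ground state is a nondegenerate singlet. Let $Q_l$ be the integral of the solid harmonic $|x|^lP_l(x_3/|x|)$ against the total charge density. $Q_0$ and all odd $Q_l$ vanish. We claim that $Q_2$ and $Q_4$ are not both zero.

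Let $\xi,\zeta$ be the positions of the two electrons relative to their protons, $\psi_0$ the product of the atomic ground states, and $\mathcal{R}$ the reduced resolvent. The leading interaction is $r^{-3}W_3$ with $W_3=\xi\cdot\zeta-3\xi_3\zeta_3$. Let $\Theta_j=|\xi|^jP_j(\xi_3/|\xi|)$, and let $m_j$ be its expectation. Every term of the multipole expansion has spherical average zero in $\zeta$. So there is no first order contribution, and $m_j=\mathcal{O}(r^{-6})$ for $j\ge1$.

In a sector of fixed angular momenta, not both zero, $\mathcal{R}$ is the inverse of a positive Schr\"odinger operator in $|\xi|,|\zeta|$, and hence it improves positivity. Thus $\mathcal{R}W_3\psi_0=W_3f_1$ and $\mathcal{R}\Theta_2\psi_0=\Theta_2f_2$ with positive functions $f_1,f_2$ of $|\xi|,|\zeta|$. Second order perturbation theory gives
\begin{align}
\lim_{r\to\infty}r^6m_2=\int\dm\xi\,\dm\zeta\ \Theta_2\,W_3^2\,\big(f_1^2+2f_1f_2\big)\,.
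\end{align}
This is positive, because the average of $W_3^2$ over the direction of $\zeta$ is $\frac23|\xi|^2|\zeta|^2(1+P_2(\xi_3/|\xi|))$.

For even $l\ge2$ the translation formula for solid harmonics reads, up to $\mathcal{O}(r^{-\infty})$,
\begin{align}
Q_l=-2\sum_{j=1}^l\binom lj(-r/2)^{l-j}m_j\,.
\end{align}
Hence $Q_4-\frac12r^2Q_2=-2r^2m_2+\mathcal{O}(r^{-5})$, which is nonzero for large $r$. We fix such an inert molecule, and let $l\in\{2,4\}$ be the order of its first nonzero multipole.\medskip\\
\textbf{Step 3} (A sharp dipole). Add a hydrogen atom on the axis of this molecule at a large distance $r'$. The ground space is now a spin doublet, and the dipole operator $\hat p$ compresses on it to a constant vector $p_0$.

In first order the molecule is not polarized, since the atom has no multipoles. The atom, whose polarizability is $\frac92$, acquires the axial dipole $\frac92(l+1)Q_l\,r'^{-l-2}(1+o(1))$. The second order term of size $r'^{-6}$ vanishes by parity. Indeed, under inversion of both fragments about their own centers, the dipole-dipole interaction is even and $\hat p$ is odd. All other terms are $\mathcal{O}(r'^{-7})$. Thus $p_0\ne0$ for large $r'$.

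Now take $k$ distant translates of this polar molecule. For $\psi$ in the product of their ground spaces, the vectors $(\hat p_i-p_0)\psi$, $i=1,\dots,k$, are orthogonal. So the total dipole has mean $kp_0$ and fluctuations of order $\sqrt k$. By Lemma \ref{far} we obtain, for every $\varepsilon\in(0,1)$, an inert molecule $\sS$ and a vector $p\ne0$ such that
\begin{align}
\|(\hat p-p)\psi\|\le\varepsilon|p|\,\|\psi\|\quad\mbox{for all ground states $\psi$ of $\sS$}\,.\label{sharp}
\end{align}
In the following, constants $C$ depend only on $\chi$ and $g$. The symbols $\mathcal{O}$ and $o$ refer to $a\to\infty$ at fixed $\sS$.\medskip\\
\textbf{Step 4} (A polarized ball). Let $Z=Z_{\sS}$ and
\begin{align}
\mu_+=\inf_{n>Z}\frac{E_{\sS}(n)-E_{\sS}(Z)}{n-Z}\in[\mu,0]\,,\qquad V_0=\mu_+-\mu+\tfrac12g\in[\tfrac12g,1]\,.
\end{align}
For all chemical potentials in $[\mu-g,\mu_+)$ the only allowed charge of $\sS$ is $0$. Set $s=V_0a^3/(4\pi|p|)$. At each of the $M$ points $y\in a\Z^3$ with $0<|y|<s$ place a copy of $\sS$, rotated so that $p$ becomes $p_y=-|p|y/|y|$. Call the resulting molecule $X_a$. Then $M=\mathcal{O}(a^6)$ and $M|p|^2a^{-3}\le Cs$.

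Let $\bar\nu=-\sum_yp_y\cdot\nabla\delta_y$ and $\phi=w_a*\bar\nu$. The function $\phi$ is a Riemann sum for the potential of the polarization $(4\pi)^{-1}\nabla V_0(1-|x|/s)_+$. Since $|\nabla^jw_a(x)|\le C_j(a+|x|)^{-j-1}$, we have uniformly in $x$
\begin{align}
\phi=V_0(1-|x|/s)_++o(1)\,,\quad\nabla\phi=\mathcal{O}(a^{-3}\log a)\,,\quad\nabla^2\phi=\mathcal{O}(a^{-4})\,.\label{phi}
\end{align}

Suppose each $\nu'_y$ is neutral and supported within $a/8$ of $y$, with dipole moment $p'_y$ and bounded second absolute moment. Point dipoles are allowed. After smearing on the scale $a$, $\nu'_y$ is the divergence of a field supported within $a/4$ of $y$, whose $L^2$ norm is at most $Ca^{-3/2}(|p'_y|+\mathcal{O}(a^{-1}))$. Therefore
\begin{align}
D_a\Big(\sum_y\nu'_y\Big)\le Ca^{-3}\sum_y\big(|p'_y|+\mathcal{O}(a^{-1})\big)^2\,.\label{dip}
\end{align}
In particular $D_a(\bar\nu)\le Cs$. Pairing $\bar\nu$ with dipoles of size $|p|$ parallel to $\nabla\phi(y)$, the Schwarz inequality gives
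\begin{align}
\sum_y|p|\,|\nabla\phi(y)|\le Cs\,.\label{grad}
\end{align}
Finally write $w(x)=w(0)-w_2|x|^2+\mathcal{O}(|x|^4)$ and define the reference energy
\begin{align}
\mathcal{U}=M\Omega_{\sS}(\mu)+\tfrac12D_a(\bar\nu)-w_2M|p|^2a^{-3}\,.
\end{align}
\textbf{Step 5} (Lower bound without excess electrons). Let $\mu'=\mu-\frac34g$. By (\ref{phi}), for large $a$,
\begin{align}
\mu-g\le\mu'+\phi\le\mu_+-\tfrac18g\,.\label{range}
\end{align}
In $H_{X_a}-\mu'\cN$ use (\ref{split}) and the inequality $\frac12D_a(\nu)\ge\int\phi\,\dm\nu-\frac12D_a(\bar\nu)$. Impose Neumann conditions on the spheres of radius $a/8$ around the points $y$, and drop the repulsion of the electrons outside. By (\ref{range}) these electrons contribute a nonnegative amount. With $\nu_y$ the charge in the ball around $y$, and $H^a_y$ the corresponding copy of $H^a_{\sS}$, we obtain
\begin{align}
H_{X_a}-\mu'\cN&\ge\sum_y\big(H^a_y-\mu'\cN_y+V_y\big)-\tfrac12D_a(\bar\nu)\,,\nonumber\\
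V_y&=\int\phi\,\dm\nu_y-\tfrac12D_a(\nu_y)\,.
\end{align}

If $\cN_y\ne Z$, the summand exceeds $\Omega_{\sS}(\mu')$ by a positive amount independent of $a$. For large $\cN_y$ this follows from (\ref{crude}) at the upper endpoint of (\ref{range}). For bounded $\cN_y$ one has $V_y=\phi(y)(Z-\cN_y)+o(1)$, and one interpolates between the bounds (\ref{fine}) at the two endpoints of (\ref{range}).

If $\cN_y=Z$, then $\|V_y\|_\infty=o(1)$, and by Taylor expansion
\begin{align}
V_yP=\big(\hat p_y\cdot\nabla\phi(y)-w_2a^{-3}|\hat p_y|^2\big)P+\mathcal{O}(a^{-4})\,.
\end{align}
By (\ref{fine}), (\ref{sharp}), and (\ref{phi}) the summand is thus, in all cases, at least
\begin{align}
\Omega_{\sS}(\mu')+p_y\cdot\nabla\phi(y)-w_2|p|^2a^{-3}-C\varepsilon\big(|p|\,|\nabla\phi(y)|+|p|^2a^{-3}\big)-\mathcal{O}(a^{-4})\,.
\end{align}
We sum over $y$, using $\sum_yp_y\cdot\nabla\phi(y)=D_a(\bar\nu)$, (\ref{grad}), and $Ma^{-4}=o(s)$. For $n\le MZ$ we may return from $\mu'$ to $\mu$, because $\Omega_{\sS}(\mu')=\Omega_{\sS}(\mu)+(\mu-\mu')Z$. The result is
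\begin{align}
E_{X_a}(n)-\mu n\ge\mathcal{U}-(C\varepsilon+o(1))s\qquad\mbox{for }n\le MZ\,.\label{low}
\end{align}
\textbf{Step 6} (Upper bound with excess electrons). By the definition of $\mu_+$ there are $k\ge1$ and a compactly supported state of $\sS$ with $Z+k$ electrons and energy at most $E_{\sS}(Z)+k(\mu_++g/8)$. Let $0<\lambda<1$. We put this state on a set $\mathcal{J}$ of $\lfloor\lambda s/k\rfloor$ points with $|y|\le gs/8$, and a vector from the range of $P$ on all other points. Let $\nu_{\mathcal{J}}=-k\sum_{y\in\mathcal{J}}\delta_y$. By averaging over the choice of $\mathcal{J}$ we can arrange that $D_a(\nu_{\mathcal{J}})\le(C\lambda^2+o(1))s$.

Let $\tilde\nu_y$ be the mean charge distribution of the molecule at $y$. In the antisymmetrized product state the interaction between different molecules is exactly
\begin{align}
\tfrac12D_a\Big(\sum_y\tilde\nu_y\Big)-\tfrac12\sum_yD_a(\tilde\nu_y)\,.
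\end{align}
Write $\sum_y\tilde\nu_y=\bar\nu+\nu_{\mathcal{J}}+\nu'$. By (\ref{sharp}) and (\ref{dip}), $D_a(\nu')\le(C\varepsilon^2+o(1))s$. Also
\begin{align}
\tfrac12\sum_yD_a(\tilde\nu_y)&\ge w_2M|p|^2a^{-3}-(C\varepsilon+o(1))s\,,\nonumber\\
D_a(\bar\nu,\nu_{\mathcal{J}})&=-k\sum_{y\in\mathcal{J}}\phi(y)\le-\big(V_0-\tfrac18g-o(1)\big)\lambda s\,.
\end{align}
The ions cost at most $(\mu_+-\mu+\frac18g)\lambda s=(V_0-\frac38g)\lambda s$. Collecting terms,
\begin{align}
\Omega_{X_a}(\mu)\le\mathcal{U}+\big(-\tfrac14g\lambda+C\lambda^2+C\varepsilon+o(1)\big)s\,.\label{up}
\end{align}
Choose $\lambda$ and then $\varepsilon$ small, depending only on $\chi$ and $g$. For large $a$ the right hand side of (\ref{up}) lies strictly below that of (\ref{low}). Hence all allowed charges of $X_a$ are negative.\medskip\\
\textbf{Step 7} (Adjusting the charge). Let $X$ have only negative allowed charges, the smallest being $-q$. If $q=1$ we set $\sA=X$. Otherwise add a copy of $\sD$ at a large distance $r$. By Lemma \ref{far} the low eigenvalues are $q_1q_2/r+\mathcal{O}(r^{-2})$ with $q_1\in\cQ_X(\mu)$ and $q_2\in\{0,1\}$. The lowest ones belong to $q_1=-q$, $q_2=1$ only. So the enlarged molecule has the single allowed charge $-q+1$. After $q-1$ such steps we arrive at a molecule $\sA$ with $\cQ_{\sA}(\mu)=\{-1\}$. $\Box$

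\end{document}
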